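\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\KM}{\mathsf{M}}
\newcommand{\KU}{\mathsf{U}}

\begin{document}

\title{Optimal uniform estimates for a parabolic system of strong competition with unequal diffusion rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the bounded nonnegative solutions of the Lotka--Volterra system
\[
\partial_tu_i-d_i\Delta u_i+k\,u_i\sum_{j\neq i}b_{ij}u_j=f_i(x,t,u),\qquad i=1,\dots,m,
\]
in $\Omega\times(0,T)$, where $\Omega\subset\mathbb R^N$, $b_{ij}=b_{ji}>0$, and the number of species and the rates $d_i>0$ are arbitrary. We determine the best interior H\"older estimate which is uniform with respect to $k$. Its exponent is $\min(1,\alpha)$, where $\alpha$ depends only on $N$ and $\kappa=\max d_i/\min d_i$, and is given by the zeros of two Kummer functions. A uniform Lipschitz bound always holds for $N=1$. For $N\geq2$ it holds if and only if $\kappa$ does not exceed a critical ratio $\kappa_N$, with $\kappa_3\approx4.51$.

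\bigskip
\noindent\textbf{A.M.S. Classification: 35K57, 35B45, 35B25, 35B65.}
\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain of $\mathbb R^N$, $N\geq1$, let $0<T<\infty$ and $m\geq2$. We deal with the nonnegative solutions $u=(u_1,\dots,u_m)\in C^{2,1}(\Omega\times(0,T))$ of
\begin{equation}\label{sys}
\partial_tu_i-d_i\Delta u_i+k\,u_i\sum_{j\neq i}b_{ij}u_j=f_i(x,t,u),\qquad i=1,\dots,m,
\end{equation}
where $d_i>0$ and $b_{ij}=b_{ji}>0$ are fixed and $k>0$ is a parameter. For $\xi\in\mathbb R^m$ we write $|\xi|=\sum|\xi_i|$. We suppose that $f$ is continuous and that, for some $\Lambda>0$,
\begin{equation}\label{hyp}
|u|\leq\Lambda,\qquad|f(x,t,\xi)|\leq\Lambda,\qquad|f(x,t,\xi)-f(x,s,\xi')|\leq\Lambda(|t-s|+|\xi-\xi'|)
\end{equation}
for all $\xi,\xi'\in[0,\infty)^m$ of norm at most $\Lambda$.

The system describes $m$ species which compete with strength $k$. As $k\to\infty$ they segregate, and the basic question is which estimates survive in the limit. For stationary solutions the answer is known. Conti, Terracini and Verzini \cite{CTV} proved uniform H\"older bounds with any exponent less than $1$, and Soave and Zilio \cite{SZ} proved uniform interior Lipschitz bounds; see \cite{Zh} for asymmetric coefficients. The rates play no role there, since one can take $d_iu_i$ as unknowns.

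In the parabolic problem they cannot be scaled out. The case of one common rate was studied by Caffarelli, Karakhanyan and Lin \cite{CKL} and by Wang and Zhang \cite{WZ}, who obtained uniqueness and Lipschitz bounds from Kato's inequality. Dancer, Wang and Zhang \cite{DWZ} proved uniform H\"older bounds for parabolic systems by blow-up and monotonicity formulas. Lipschitz segregated solutions for two species with fully nonlinear diffusion were recently constructed in \cite{CMST}.

For two species with $d_1\neq d_2$ and $f=0$, the difference $u_1-u_2$ converges to a solution of the scalar equation
\begin{equation}\label{two}
Z_t=\Delta(d_1Z^+-d_2Z^-),
\end{equation}
see \cite{Ev,DHMP}. Caffarelli and Stefanelli \cite{CS} found a self-similar solution of (\ref{two}) which is not Lipschitz in time. Kriventsov and Soria-Carro \cite{KS} proved that flat free boundaries are smooth, and asked about Lipschitz continuity in space. Equation (\ref{two}) gives no estimate for finite $k$, and for $m\geq3$ there is neither a scalar reduction nor a comparison principle. To our knowledge, the best uniform estimate for (\ref{sys}) with unequal rates was not known, even for two species.

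We set
\[
d_-=\min d_i,\qquad d_+=\max d_i,\qquad\kappa=d_+/d_-.
\]
Let $a_0=0$ if $N\geq2$ and $a_0=1/2$ if $N=1$. For $a\in(a_0,1]$, the Kummer functions $\KM(-a,N/2,\cdot)$ and $\KU(-a,N/2,\cdot)$ each have exactly one positive zero, denoted by $z_1(a)$ and $z_2(a)$ respectively. We define the exponent $\alpha=\alpha(N,\kappa)\in(2a_0,2]$ and the critical ratio $\kappa_N$ by
\begin{equation}\label{alpha}
\frac{z_1(\alpha/2)}{z_2(\alpha/2)}=\kappa,\qquad\kappa_N=\frac{z_1(1/2)}{z_2(1/2)}\quad(N\geq2),\qquad\kappa_1=\infty.
\end{equation}
By Lemma \ref{zeros} below, $\alpha$ decreases from $2$ to $2a_0$ as $\kappa$ goes from $1$ to $\infty$. Thus $\alpha\geq1$ exactly when $\kappa\leq\kappa_N$. Our main result is the following:

\begin{theorem}\label{main}
Let $u$ be a nonnegative solution of (\ref{sys}) satisfying (\ref{hyp}), and let $\gamma=\min(1,\alpha)$. Then for any $\omega\subset\subset\Omega$ and $T_1\in(0,T)$,
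\begin{equation}\label{hol}
|u(x,t)-u(y,s)|\leq C\big(|x-y|+|t-s|^{1/2}\big)^{\gamma}\qquad\text{in }\omega\times[T_1,T),
\end{equation}
where $C$ depends only on $N,(d_i),(b_{ij}),\Lambda,\omega,\Omega,T_1,T$. In particular, $\nabla u$ is locally bounded independently of $k$ when $\kappa\leq\kappa_N$.
\end{theorem}

It rests on a uniform estimate of the time derivative:

\begin{theorem}\label{time}
Under the same assumptions, for all $x\in\mathbb R^N$, $r>0$ and $t\in[T_1,T)$,
\begin{equation}\label{mor}
\int_{T_1}^T\int_\omega|\partial_tu|^2\leq C,\qquad\int_{\omega\cap B_r(x)}|\partial_tu(\cdot,t)|\leq Cr^{N-2+\alpha},
\end{equation}
with $C$ as above.
\end{theorem}

Finally, the exponent cannot be improved, so that the Lipschitz bound fails above the critical ratio:

\begin{theorem}\label{opt}
Let $N\geq2$, $\kappa>\kappa_N$ and $f=0$. There are a ball $B\supset\supset B_1$ and nonnegative solutions $u^k$ of (\ref{sys}) in $B\times(-1,0)$, uniformly bounded and with initial and boundary data independent of $k$, such that for every $\gamma'\in(\alpha,1]$,
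\[
\lim_{k\to\infty}\ \sup_{-1/2<t<0}\ \sup_{x\neq y\in B_1}\frac{|u^k(x,t)-u^k(y,t)|}{|x-y|^{\gamma'}}=\infty.
\]
\end{theorem}

The proof of Theorem \ref{time} starts from a bound of $\partial_tu$ in $L^{1/2}$, obtained with test functions. We raise it to $L^2$ by a mean value inequality with exponent less than $1$, and then test with a self-similar function. Theorem \ref{main} follows from a reflection argument at fixed time, except for $\kappa=\kappa_N$, where a logarithm has to be removed by compactness. Some related questions are listed at the end.

\section{Some self-similar solutions}

We set $\nu=N/2$. The functions $\KM(c,\nu,z)$ and $\KU(c,\nu,z)$ solve $zh''+(\nu-z)h'-ch=0$, and we use the following facts from \cite[Chapter 13]{AS}. Both are positive on $(0,\infty)$ when $c\geq0$, and $\KU(c,\nu,z)\sim z^{-c}$ as $z\to\infty$. Moreover
\begin{equation}\label{der}
\KM'(c,\nu,z)=\tfrac c\nu\KM(c+1,\nu+1,z),\qquad\KU'(c,\nu,z)=-c\,\KU(c+1,\nu+1,z),
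\end{equation}
and
\begin{equation}\label{cont}
zh'+(\nu-c-z)h=\begin{cases}(\nu-c)\,\KM(c-1,\nu,z)&\text{if }h=\KM(c,\nu,\cdot),\\-\KU(c-1,\nu,z)&\text{if }h=\KU(c,\nu,\cdot).\end{cases}
\end{equation}

\begin{lemma}\label{zeros}
For $a\in(a_0,1]$, the function $\KM(-a,\nu,\cdot)$ is decreasing, the function $\KU(-a,\nu,\cdot)$ is increasing, and each has one positive zero. The ratio $z_1/z_2$ is a continuous decreasing bijection from $(a_0,1]$ onto $[1,\infty)$.
\end{lemma}

\begin{proof}
For $a=1$ the functions are $1-z/\nu$ and $z-\nu$, so $z_1=z_2=\nu$. Let $a<1$. By (\ref{der}), the first function decreases from $1$ to $-\infty$ and the second increases to $\infty$, both with nonvanishing derivative. As $z\to0$, the second tends to $-\infty$ if $N\geq2$, and to $\Gamma(1/2)/\Gamma(1/2-a)<0$ if $N=1$. Thus the zeros exist, are simple, and depend continuously on $a$.

Let $a<a'$, and let $g,\tilde g$ be the solutions of one kind with $c=-a$ and $c=-a'$. Then
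\[
\big(z^\nu e^{-z}(g'\tilde g-\tilde g'g)\big)'=(a'-a)z^{\nu-1}e^{-z}g\tilde g.
\]
If $z_1(a')\geq z_1(a)$, integration over $(0,z_1(a))$ gives a nonpositive left side and a positive right side. If $z_2(a')\leq z_2(a)$, the same happens over $(z_2(a),\infty)$. Hence $z_1$ is decreasing and $z_2$ is increasing. Finally $\KU(-a_0,\nu,z)=z^{a_0}>0$, so $z_2(a)\to0$ as $a\to a_0$.
\end{proof}

From now on
\[
a=\alpha/2,\qquad\beta=N-2+\alpha\in(0,N],\qquad\ell^2=4d_-z_1(a)=4d_+z_2(a).
\]
The last equality is (\ref{alpha}). For $\tau>0$ we write $z_\pm=|x|^2/(4d_\pm\tau)$.

We need two functions. The first is the source-type solution of Barenblatt's equation of elasto-plastic filtration, see \cite{KPV}. The second is of the type constructed in \cite{CS}. We give the construction, because it is essential that the same $\alpha$ governs both.

\begin{lemma}\label{self}
(i) There is a positive function $\Phi(x,\tau)=\tau^{-\beta/2}F(x/\sqrt\tau)$, with $F\in C^2(\mathbb R^N)$ and $F,\nabla F$ exponentially decaying, such that
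\begin{equation}\label{bell}
\Phi_\tau=\max(d_-\Delta\Phi,\,d_+\Delta\Phi).
\end{equation}
(ii) There is $W\in C^1(\mathbb R^N\times(-\infty,0))$, bounded on bounded sets, such that $Z=W^+/d_+-W^-/d_-$ satisfies $Z_t=\Delta W$ in the sense of distributions, and $W(x,t)\to(4d_+)^{-a}|x|^\alpha$ as $t\uparrow0$.
\end{lemma}

\begin{proof}
Let $z=|x|^2/(4d\tau)$ with $d>0$. A direct computation gives two facts:
\begin{itemize}
\item $\tau^{-\beta/2}e^{-z}h(z)$ solves $w_\tau=d\Delta w$ when $h$ solves Kummer's equation with $c=\nu-\beta/2=1-a$;
\item $\tau^ah(z)$ solves $-w_\tau=d\Delta w$ when $h$ solves it with $c=-a$.
\end{itemize}

(i) Set
\[
\Phi=\begin{cases}\tau^{-\beta/2}e^{-z_-}\KM(1-a,\nu,z_-)&\text{if }|x|\leq\ell\sqrt\tau,\\A\tau^{-\beta/2}e^{-z_+}\KU(1-a,\nu,z_+)&\text{if }|x|\geq\ell\sqrt\tau,\end{cases}
\]
where $A>0$ makes $\Phi$ continuous. By (\ref{cont}), $\tau^{1+\beta/2}\Phi_\tau$ equals
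\[
-\tfrac\beta2e^{-z_-}\KM(-a,\nu,z_-)\leq0\ \text{ inside},\qquad Ae^{-z_+}\KU(-a,\nu,z_+)\geq0\ \text{ outside}.
\]
Both expressions vanish on $|x|=\ell\sqrt\tau$. On each side of this interface we therefore have $x\cdot\nabla\Phi=-\beta\Phi$ and $\Delta\Phi=0$, so $F$ is $C^2$. The signs give (\ref{bell}).

(ii) With $\tau=-t$, set $W=-A'\tau^a\KM(-a,\nu,z_-)$ inside and $W=\tau^a\KU(-a,\nu,z_+)$ outside. Both pieces vanish on the interface and have positive radial derivative there, so some $A'>0$ makes $W$ of class $C^1$. Then $W_t=d_-\Delta W$ where $W<0$, and $W_t=d_+\Delta W$ where $W>0$. This gives $Z_t=\Delta W$. The other assertions follow from $\KU(-a,\nu,z)\sim z^a$.
\end{proof}

\begin{remark}
For $N=3$ we have
\[
\KU(-\tfrac12,\tfrac32,z)=z^{1/2}-\tfrac12z^{-1/2},\qquad\KM(-\tfrac12,\tfrac32,z)=1-\sum_{n\geq1}\frac{z^n}{(4n^2-1)\,n!}.
\]
The zeros are $1/2$ and a number in $(2.25,2.26)$. Hence $4.5<\kappa_3<4.52$.
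\end{remark}

\section{Local a priori estimates}

\begin{notation}
We set $Q_r(x_0,t_0)=B_r(x_0)\times(t_0-r^2,t_0]$ and $Q_r=Q_r(0,0)$. A cut-off function for a cylinder is smooth, has values in $[0,1]$, and vanishes near the parabolic boundary. We denote by $\mathcal A$ the class of pairs $(\rho,\sigma)$ of continuous nonnegative functions on $\overline{Q_1}$ such that
\[
d_-\rho\leq\sigma\leq d_+\rho,\qquad\rho_t\leq\Delta\sigma\quad\text{in the sense of distributions}.
\]
No constant depends on $k$.
\end{notation}

We begin with the cancellation which comes from the symmetry of $(b_{ij})$, as in \cite{WZ}.

\begin{lemma}\label{kato}
Let $u,\tilde u$ be nonnegative solutions of (\ref{sys}), with the right-hand side replaced by continuous functions $g,\tilde g$. Let $\delta=u-\tilde u$ and $\bar u=(u+\tilde u)/2$. Then, in the sense of distributions,
\begin{gather}
(\partial_t-d_i\Delta)|\delta_i|+k|\delta_i|\sum_{j\neq i}b_{ij}\bar u_j\leq k\bar u_i\sum_{j\neq i}b_{ij}|\delta_j|+|g_i-\tilde g_i|,\label{k1}\\
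\partial_t|\delta|-\Delta\sum_id_i|\delta_i|\leq|g-\tilde g|.\label{k2}
\end{gather}
\end{lemma}

\begin{proof}
We have $u_iu_j-\tilde u_i\tilde u_j=\delta_i\bar u_j+\bar u_i\delta_j$, so Kato's inequality gives (\ref{k1}). When we sum over $i$, the terms containing $k$ cancel.
\end{proof}

For a solution of (\ref{sys}), (\ref{hyp}) we put
\begin{equation}\label{rho}
e_i=|\partial_tu_i|,\qquad\rho=1+\sum_ie_i,\qquad\sigma=d_-+\sum_id_ie_i.
\end{equation}
Take $\tilde u=u(\cdot,\cdot-h)$ in Lemma \ref{kato}, divide by $h$ and let $h\downarrow0$. We obtain
\begin{gather}
(\partial_t-d_i\Delta)e_i+ke_i\sum_{j\neq i}b_{ij}u_j\leq ku_i\sum_{j\neq i}b_{ij}e_j+\Lambda\rho,\label{e1}\\
\rho_t\leq\Delta\sigma+\Lambda\rho.\label{e2}
\end{gather}
Thus $e^{-\Lambda t}(\rho,\sigma)\in\mathcal A$ whenever $u$ is defined near $\overline{Q_1}$. The first bound that we have for $\rho$ is weaker than $L^1$.

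\begin{lemma}\label{weak}
If $u$ satisfies (\ref{sys}), (\ref{hyp}) near $\overline{Q_2}$, then $\iint_{Q_1}\rho^{1/2}\leq C$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a cut-off function for $Q_2$, equal to $1$ on $Q_{3/2}$. Testing the $i$-th equation with $\zeta$ and with $u_i\zeta^2$ gives
\begin{equation}\label{int}
\iint_{Q_{3/2}}\Big(ku_i\sum_{j\neq i}b_{ij}u_j+|\nabla u_i|^2\Big)\leq C.
\end{equation}
Let $\zeta_1$ be a cut-off function for $Q_{3/2}$, equal to $1$ on $Q_1$. For $t<0$, the function $\zeta_1u_i$ is the heat potential of $\mathbf 1_{\{t<0\}}(\partial_t-d_i\Delta)(\zeta_1u_i)$, and this source is bounded in $L^1$ by (\ref{int}). The operator which maps a source to the time derivative of its heat potential is of weak type $(1,1)$, see \cite{FR}. Hence $|\{e_i>\lambda\}\cap Q_1|\leq C/\lambda$ for all $\lambda>0$, and the claim follows.
\end{proof}

Next we prove a mean value inequality for $\mathcal A$. Its first step is a local form of the duality estimate of Pierre and Schmitt \cite{PS}. We then lower the exponent below $1$ and absorb the remaining factor by a bootstrap, as Bidaut-V\'eron, Garc\'ia-Huidobro and Yarur do in \cite[Section 3]{BGY} for subsolutions of the heat equation.

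\begin{lemma}\label{mean}
If $(\rho,\sigma)\in\mathcal A$, then
\[
\|\rho\|_{L^2(Q_{1/2})}\leq C(N,d_\pm)\Big(\iint_{Q_1}\rho^{1/2}\Big)^2.
\]
\end{lemma}

\begin{proof}
Let $y(r)=\|\rho\|_{L^2(Q_r)}$ and $Y=(\iint_{Q_1}\rho^{1/2})^2$; we may suppose $Y>0$. Let $1/2\leq r<R\leq1$, $\delta=R-r$ and $\varepsilon=2/(N+2)$. We first show that
\begin{equation}\label{rev}
y(r)^2\leq C\delta^{-4}\|\rho\|_{L^1(Q_R)}^{\varepsilon}\,y(R)^{2-\varepsilon}.
\end{equation}
Mollification preserves the inequalities defining $\mathcal A$, so we may take $\rho$ and $\sigma$ smooth. Let $\zeta$ be a cut-off function for $Q_R$, equal to $1$ on $Q_r$, with $|\zeta_t|+|\nabla\zeta|+|\Delta\zeta|\leq C\delta^{-2}$. Set $\chi=\zeta\rho$. Testing with $\zeta$ gives
\begin{equation}\label{sup}
\sup_t\|\chi(t)\|_{L^1}\leq C\delta^{-2}\|\rho\|_{L^1(Q_R)}.
\end{equation}
Let $\psi(t)\geq0$ solve $-\Delta\psi=\chi$ in $B_1$, with $\psi=0$ on $\partial B_1$. Then
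\[
\frac12\frac d{dt}\int|\nabla\psi|^2=\int\chi_t\psi\leq\int\zeta_t\rho\psi+\int\sigma\big(\psi\Delta\zeta+2\nabla\zeta\cdot\nabla\psi-\zeta\chi\big).
\]
We integrate in time. Since $\psi(-1)=0$, the Poincar\'e inequality gives
\[
d_-\,y(r)^2\leq\iint\zeta^2\rho\sigma\leq C\delta^{-2}y(R)\,\|\nabla\psi\|_{L^2(Q_1)}.
\]
The embedding $H_0^1(B_1)\subset L^{2+4/N}$ and the H\"older inequality give
\[
\|\nabla\psi(t)\|_{L^2}\leq C\|\chi(t)\|_{L^1}^{\varepsilon}\|\chi(t)\|_{L^2}^{1-\varepsilon}.
\]
Together with (\ref{sup}), this proves (\ref{rev}).

Now $\|\rho\|_{L^1(Q_R)}\leq Y^{1/3}y(R)^{2/3}$. Setting $q=1-\varepsilon/6$ and $y_n=y(1-2^{-n-1})/Y$, we obtain
\[
y_n\leq C4^ny_{n+1}^q.
\]
The sequence $(y_n)$ is bounded and $q<1$. Hence $y_0\leq\prod_{n\geq0}(C4^n)^{q^n}<\infty$.
\end{proof}

\begin{lemma}\label{decay}
If $(\rho,\sigma)\in\mathcal A$ and $0<r\leq1/2$, then
\[
\int_{B_r}\rho(\cdot,0)\leq C(N,d_\pm)\,r^\beta\iint_{Q_1}\rho.
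\]
\end{lemma}

\begin{proof}
Let $\Psi(x,t)=\Phi(x,r^2-t)$. By (\ref{bell}), $\rho\Psi_t+\sigma\Delta\Psi\leq0$. Let $\zeta$ be a cut-off function for $Q_1$, equal to $1$ on $Q_{1/2}$. Testing with $\zeta\Psi$, we find
\[
\int(\rho\zeta\Psi)(\cdot,0)\leq\iint\big(\rho(\zeta\Psi)_t+\sigma\Delta(\zeta\Psi)\big)\leq C\iint_{Q_1\setminus Q_{1/2}}\rho\,(\Psi+|\nabla\Psi|).
\]
On $Q_1\setminus Q_{1/2}$, the functions $\Psi$ and $\nabla\Psi$ are bounded independently of $r$. On $B_r$ we have $\Psi(\cdot,0)\geq cr^{-\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{time}]
A translation and a parabolic dilation by a factor $R\leq1$ multiply $k$ and $f$ by $R^2$ and preserve (\ref{hyp}). Lemmas \ref{weak} and \ref{mean} therefore bound $\rho$ in $L^2$ on interior cylinders of a fixed size. A covering gives the first estimate in (\ref{mor}).

After scaling, Lemma \ref{decay} reads
\begin{equation}\label{scal}
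\int_{B_r(x_0)}\rho(\cdot,t_0)\leq C\Big(\frac rR\Big)^\beta R^{-2}\iint_{Q_R(x_0,t_0)}\rho,\qquad0<r\leq R/2,
\end{equation}
whenever $R\leq1$ and $\overline{Q_R(x_0,t_0)}\subset\Omega\times(0,T)$. With $R$ fixed, this gives the second estimate for small balls centered in $\omega$. The other balls are handled by covering. Note that the estimate holds for $\rho$ as well as for $|\partial_tu|$.
\end{proof}

\section{H\"older estimates}

At a fixed time, $u$ solves the elliptic system
\begin{equation}\label{ell}
-d_i\Delta u_i+k\,u_i\sum_{j\neq i}b_{ij}u_j=g_i,
\end{equation}
where $g=f-\partial_tu$ and $|g|\leq C\rho$. We show that its solutions obey the same potential estimates as those of the Poisson equation. For this we combine Lemma \ref{kato} with the classical reflection argument of \cite[Section 3.4]{GT}.

\begin{lemma}\label{refl}
Let $u\geq0$ be a $C^2$ solution of (\ref{ell}) near $\overline{B_R(x_0)}$. Let $x,y\in B_R(x_0)$ have midpoint $x_0$, and set $h=|x-y|$. Then, with $C=C(N,d_\pm)$,
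\begin{equation}\label{pot}
|u(x)-u(y)|\leq C\frac hR\sup_{B_R(x_0)}|u|+C\big(P(x)+P(y)\big),
\end{equation}
where
\[
P(p)=\int_{B_R(x_0)}|g(\xi)|\int_{|p-\xi|}^{|p-\xi|+h}s^{1-N}ds\,d\xi.
\]
Consequently
\begin{equation}\label{grad}
|\nabla u(x_0)|\leq\frac CR\sup_{B_R(x_0)}|u|+C\int_{B_R(x_0)}\frac{|g(\xi)|}{|\xi-x_0|^{N-1}}\,d\xi.
\end{equation}
\end{lemma}

\begin{proof}
Take $x_0=0$ and $x=(0,\dots,0,h/2)$. Let $\xi^*$ be the reflection of $\xi$ across $\{\xi_N=0\}$, so that $y=x^*$. The function $u(\xi^*)$ solves (\ref{ell}) with right side $g(\xi^*)$. By (\ref{k2}), the function $D(\xi)=\sum d_i|u_i(\xi)-u_i(\xi^*)|$ satisfies
\[
-\Delta D\leq|g(\xi)|+|g(\xi^*)|\quad\text{in }B_R^+=B_R\cap\{\xi_N>0\},
\]
and it vanishes on $\{\xi_N=0\}$.

The Green function of the half-space is
\[
G(p,\xi)=|\mathbb S^{N-1}|^{-1}\int_{|p-\xi|}^{|p^*-\xi|}s^{1-N}ds.
\]
The harmonic polynomial $H(\xi)=|\xi|^2-N\xi_N^2+NR\xi_N$ satisfies $H\geq|\xi|^2$ in $B_R^+$. By the maximum principle,
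\[
D(x)\leq2d_+\frac{H(x)}{R^2}\sup_{B_R}|u|+\int_{B_R^+}G(x,\xi)\big(|g(\xi)|+|g(\xi^*)|\big)d\xi.
\]
Since $H(x)\leq NRh/2$ and $|x^*-\xi|\leq|x-\xi|+h$, we get (\ref{pot}). The inner integral in $P(p)$ is at most $h|p-\xi|^{1-N}$. Dividing by $h$ and letting $h\to0$ gives (\ref{grad}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\kappa\neq\kappa_N$]
Fix a small $R>0$, and use Theorem \ref{time} on a neighborhood of $\overline\omega$. At each time $t\in[T_1,T)$, the measure $\mu=|g|\mathbf 1_{B_R(x_0)}d\xi$ satisfies $\mu(B_s(p))\leq Cs^\beta$ for all $p$ and $s$. We split $P(p)$ according to whether $|p-\xi|<h$ or not:
\[
P(p)\leq\int_0^{2h}s^{1-N}\mu(B_s(p))\,ds+Ch\sum_{j\geq0,\ 2^jh\leq2R}(2^jh)^{1-N+\beta}.
\]
Recall that $1-N+\beta=\alpha-1$. By (\ref{pot}), $|u(x,t)-u(y,t)|\leq C\varpi(h)$ for small $h$, where
\[
\varpi(h)=h^\gamma\quad\text{if }\alpha\neq1,\qquad\varpi(h)=h\log(1/h)\quad\text{if }\alpha=1.
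\]
Next let $t-s=r^2$ be small. Comparing $u(x,\cdot)$ with the average of $u$ on $B_r(x)$, we find
\begin{equation}\label{tt}
|u(x,t)-u(x,s)|\leq C\varpi(r)+Cr^{-N}\int_s^t\int_{B_r(x)}|\partial_tu|\leq C\varpi(r)+Cr^\alpha.
\end{equation}
For points at a distance bounded below we use $|u|\leq\Lambda$. This proves (\ref{hol}) when $\alpha\neq1$. For $\alpha=1$ it proves a modulus of continuity independent of $k$, which we use in the next section.
\end{proof}

\section{The critical ratio}

Here $N\geq2$ and $\kappa=\kappa_N$, so that $\alpha=1$ and $\beta=N-1$. Fix $(x_0,t_0)\in\omega\times[T_1,T)$. For small $r$ we set
\[
S(r)=\sup_{Q_r(x_0,t_0)}|u|,\qquad\theta(r)=r^{-N-1}\iint_{Q_r(x_0,t_0)}\rho.
\]
By Theorem \ref{time} and (\ref{scal}),
\begin{equation}\label{th}
\theta(r)\leq C,\qquad\theta(\lambda r)\leq C_0\theta(r)\quad\text{for }0<\lambda\leq1/4,
\end{equation}
where $C_0\geq1$ does not depend on $\lambda$. In view of (\ref{grad}), we need $\theta$ to be summable over the scales where $S(r)/r$ is large. At such scales $u$ is almost stationary, and this improves the decay of $\theta$.

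We use the following result of Tavares and Terracini \cite[Theorem 1.1 and Section 8]{TT}; see also \cite{CKL}. Let $w=(w_1,\dots,w_m)\not\equiv0$ be continuous, nonnegative and locally $H^1$ in a ball, and suppose that
\begin{equation}\label{S}
w_iw_j=0\ \ (i\neq j),\qquad-\Delta w_i\leq0,\qquad-\Delta\Big(w_i-\sum_{j\neq i}w_j\Big)\geq0.
\end{equation}
Then $\{w=0\}$ has Hausdorff dimension at most $N-1$. In particular it has measure zero.

\begin{lemma}\label{imp}
There is $C_1=C_1(N,d_\pm)$ with the following property. For every $\lambda\in(0,1/4]$ there is $K>1$, depending only on $\lambda$ and the data listed in Theorem \ref{main}, such that the conditions
\begin{equation}\label{cond}
r\leq1/K,\qquad S(r)\geq Kr,\qquad kr^2S(r)\geq K,\qquad S(\lambda r)\geq\lambda^2S(r)
\end{equation}
imply $\theta(\lambda r)\leq C_1\lambda\,\theta(r)+r^{1/2}$.
\end{lemma}

\begin{proof}
The constant $C_1$ is chosen at the end. Suppose that the statement fails for some $\lambda$. Then there are solutions, centers and radii $r=r_n$ which satisfy (\ref{cond}) with $K=K_n\to\infty$ and violate the conclusion. Set
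\[
v^n(x,t)=u(x_0+rx,t_0+r^2t)/S(r).
\]
Then $|v^n|\leq1$ in $Q_1$. It solves (\ref{sys}) with parameter $k_n'=kr^2S(r)\to\infty$, and with a right side whose size and Lipschitz constant tend to $0$. Moreover
\[
\iint_{Q_1}|\partial_tv^n|\leq r\theta(r)/S(r)\to0.
\]
By the modulus of continuity of Section 4, a subsequence converges locally uniformly in $B_1\times(-1,0]$ to a function $v(x)$. The last condition in (\ref{cond}) shows that $v\not\equiv0$.

Set $w_i=d_iv_i$. Estimate (\ref{int}) gives $w_iw_j=0$ for $i\neq j$, and the $i$-th equation gives $-\Delta w_i\leq0$. In particular $w\in H^1_{loc}$. Subtract all the other equations from the $i$-th one. The competition terms then contribute
\[
k_n'\sum_{j\neq i}\sum_{l\neq i,j}b_{jl}v_j^nv_l^n\geq0
\]
to the right side. Thus (\ref{S}) holds, and $\{v=0\}$ has measure zero. Define $\bar d(x)=d_l$ on $\{v_l>0\}$.

Let $A_n$ be the average of $\rho$ on $Q_r(x_0,t_0)$. We have $C_0\theta(r)\geq\theta(\lambda r)>r^{1/2}$, so $A_n\geq cr^{-1/2}\to\infty$. Denote by $e_{i,n},\rho_n,\sigma_n$ the functions (\ref{rho}), transported to $Q_1$ and divided by $A_n$. Then $\rho_n$ has average $1$ and $\partial_t\rho_n\leq\Delta\sigma_n+\Lambda r^2\rho_n$. By Lemma \ref{mean}, a subsequence of $(\rho_n,\sigma_n)$ converges weakly in $L^2(Q_{1/2})$ to a pair $(\bar\rho,\bar\sigma)$ with
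\[
\bar\rho_t\leq\Delta\bar\sigma,\qquad\|\bar\sigma\|_{L^2(Q_{1/2})}\leq C(N,d_\pm).
\]

Let $\zeta\geq0$ be a test function supported in $\{v_l>0\}\times(-1,0)$, and let $j\neq l$. On the support of $\zeta$ we have $v_l^n\geq c>0$ for large $n$, and $v_j^n\to0$ uniformly. Test the rescaled inequality (\ref{e1}) for $e_{j,n}$ with $\zeta$, and divide by $k_n'$. This gives
\[
\iint e_{j,n}\zeta\leq C\Big(\sup_{\operatorname{supp}\zeta}v_j^n+\frac1{k_n'}\Big)\to0.
\]
Since also $1/A_n\to0$, we conclude that $\bar\sigma=\bar d\bar\rho$ almost everywhere. Therefore
\[
\bar d(x)^{-1}\,\partial_t\bar\sigma\leq\Delta\bar\sigma,
\]
with a coefficient which does not depend on time.

Mollification in time preserves this inequality. The mollified function is nonnegative and its Laplacian is bounded below by an $L^2$ function, so its gradient is locally in $L^2$ by Caccioppoli's inequality. Moser's local maximum estimate, with respect to the measure $dx/\bar d$, therefore applies (see \cite{Mo,SC}). It gives $\bar\rho\leq C_2(N,d_\pm)$ in $Q_{1/4}$. Hence
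\[
\frac{\theta(\lambda r_n)}{\theta(r_n)}=\frac\lambda{|Q_\lambda|}\iint_{Q_\lambda}\rho_n\longrightarrow\frac\lambda{|Q_\lambda|}\iint_{Q_\lambda}\bar\rho\leq C_2\lambda.
\]
This is a contradiction if $C_1=C_2+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\kappa=\kappa_N$]
Choose $\lambda\leq1/4$ such that $q=C_1\lambda^{1/2}\leq1/(4C_0)$, and let $K$ be given by Lemma \ref{imp}. Fix a small $r_0\leq1/K$, and set $r_j=\lambda^jr_0$ and $\theta_j=\theta(r_j)$.

Let $J$ be the first index with $kr_J^2S(r_J)<K$. Let $I$ be the last index $j\leq J$ with $S(r_j)<Kr_j$, and let $I=0$ if there is none. In both cases $S(r_I)\leq Cr_I$. We claim that
\begin{equation}\label{sum}
\sum_{j\geq I}\theta_j\leq C.
\end{equation}

\emph{The scales $j\geq J$.} In $Q_{r_J}(x_0,t_0)$, inequality (\ref{e1}) gives $(\partial_t-d_i\Delta)e_i\leq Cr_J^{-2}\rho$ for each $i$. Apply the local $L^p$--$L^{p'}$ estimate for subsolutions of the heat equation, valid for $0\leq1/p-1/p'<2/(N+2)$, finitely many times. It bounds $\rho$ in $Q_{r_J/2}(x_0,t_0)$ by a constant times its average on $Q_{r_J}(x_0,t_0)$. Hence $\theta_j\leq C\lambda^{j-J}\theta_J$.

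\emph{The scales $I<j\leq J$.} Set $\Theta_j=\theta_j+r_j^{1/2}/\lambda$. Call an index $j\in(I,J)$ bad if $S(r_{j+1})<\lambda^2S(r_j)$, and good otherwise. For a bad index, (\ref{th}) gives $\Theta_{j+1}\leq C_0\Theta_j$. For a good index all the conditions (\ref{cond}) hold, and Lemma \ref{imp} gives $\Theta_{j+1}\leq q\Theta_j$, because $C_1\geq2$.

Let $I<n\leq J$, and let $n_b$ be the number of bad indices in $(I,n)$. Then
\[
K\lambda^{n-I}r_I\leq S(r_n)\leq\lambda^{2n_b}S(r_I)\leq C\lambda^{2n_b}r_I,
\]
so $n_b\leq(n-I)/2+C$. Therefore
\[
\Theta_n\leq C_0^{n_b}q^{\,n-I-1-n_b}\Theta_{I+1}\leq C(C_0q)^{(n-I)/2}\leq C2^{-(n-I)}.
\]
This proves (\ref{sum}).

Now apply (\ref{grad}) with $R=r_I/2$. By (\ref{scal}), the annulus $r_{j+1}/2\leq|\xi-x_0|<r_j/2$ contributes at most $C\theta_j$ to the integral. Hence
\[
|\nabla u(x_0,t_0)|\leq CS(r_I)/r_I+C\sum_{j\geq I}\theta_j\leq C.
\]
We use this on a neighborhood of $\overline\omega$. Then (\ref{tt}) holds with $\varpi(r)=r$, and (\ref{hol}) follows.
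\end{proof}

\section{Optimality results}

\begin{proof}[Proof of Theorem \ref{opt}]
Number the species so that $d_1=d_+$ and $d_2=d_-$, and take $u_j=0$ for $j\geq3$. Let $W,Z$ be as in Lemma \ref{self}, and let $B=B_2$. Let $(u_1,u_2)$ solve (\ref{sys}) in $B\times(-1,0)$, with $u_1=Z^+$ and $u_2=Z^-$ on the parabolic boundary. By the standard theory this solution exists, is smooth inside, and is continuous up to the parabolic boundary. It is nonnegative and bounded by the supremum of the data.

We show that it converges to $(Z^+,Z^-)$ as $k\to\infty$. Set
\[
e=u_1-u_2-Z,\qquad E=d_+u_1-d_-u_2-W,\qquad\eta=\min(u_1,u_2).
\]
Then $e_t=\Delta E$, and $e,E$ vanish on the parabolic boundary. If $\mathcal G$ is the Green operator of $-\Delta$ in $B$, it follows that $\mathcal Ge(t)=-\int_{-1}^tE$. Since $\mathcal G$ is symmetric,
\[
\frac d{dt}\int_Be\,\mathcal Ge=-2\int_BeE.
\]
Since $\mathcal G$ is positive, we deduce $\iint eE\leq0$.

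Let $\varphi(z)=d_+z^+-d_-z^-$. Then
\[
E=\varphi(u_1-u_2)-\varphi(Z)+(d_+-d_-)\eta,
\]
so $eE\geq d_-e^2-d_+|e|\eta$. Therefore $\|e\|_{L^2}\leq\kappa\|\eta\|_{L^2}$. Now $\eta$ is uniformly bounded, $\eta^2\leq u_1u_2$, and $ku_1u_2$ is locally bounded in $L^1$ by (\ref{int}). Hence $\eta\to0$ and $e\to0$ in $L^2$. In particular,
\[
u_1=(u_1-u_2)^++\eta\longrightarrow W^+/d_+\quad\text{in }L^2(B\times(-1,0)).
\]

Suppose that the quotient in the statement stays bounded along a sequence $k\to\infty$. Then $W^+(\cdot,t)$ is bounded in $C^{\gamma'}(B_1)$ for $-1/2<t<0$. Letting $t\uparrow0$, we find that $|x|^\alpha\in C^{\gamma'}(B_1)$, which is false for $\gamma'>\alpha$.
\end{proof}

\begin{remark}
The same argument with $W=x_1$ gives solutions whose first component converges to $x_1^+/d_+$. So the Lipschitz bound for $\kappa\leq\kappa_N$ cannot be replaced by compactness in $C^1$.
\end{remark}

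\begin{remark}
Theorems \ref{main} and \ref{time} extend to positive coefficients such that $b_{ij}c_j=b_{ji}c_i$ for some $c_i>0$, by taking $u_i/c_i$ as unknowns. For two species this covers all positive $b_{12}$ and $b_{21}$.
\end{remark}

\noindent\textbf{Open problems:}

1) Does Theorem \ref{main} hold for the variational coupling $k\,u_i\sum_{j\neq i}b_{ij}u_j^2$? The cancellation of Lemma \ref{kato} is lost in that case.

2) For $m\geq3$ and unequal rates, what is the best exponent when $(b_{ij})$ cannot be made symmetric?

\begin{thebibliography}{99}

\bibitem{AS} M. Abramowitz and I. A. Stegun, \emph{Handbook of Mathematical Functions}, National Bureau of Standards, 1964.

\bibitem{BGY} M.-F. Bidaut-V\'eron, M. Garc\'ia-Huidobro and C. Yarur, Backward blow-up estimates and initial trace for a parabolic system of reaction-diffusion, Adv. Nonlinear Stud. 10 (2010).

\bibitem{CKL} L. A. Caffarelli, A. L. Karakhanyan and F.-H. Lin, The geometry of solutions to a segregation problem for nondivergence systems, J. Fixed Point Theory Appl. 5 (2009), 319--351.

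\bibitem{CS} L. A. Caffarelli and U. Stefanelli, A counterexample to $C^{2,1}$ regularity for parabolic fully nonlinear equations, Comm. Partial Differential Equations 33 (2008), 1216--1234.

\bibitem{CMST} E. Casey, C. Mihaila, M. Soria-Carro and C. Torres-Latorre, A fully nonlinear parabolic segregation problem, arXiv:2610.38480.

\bibitem{CTV} M. Conti, S. Terracini and G. Verzini, Asymptotic estimates for the spatial segregation of competitive systems, Adv. Math. 195 (2005), 524--560.

\bibitem{DHMP} E. N. Dancer, D. Hilhorst, M. Mimura and L. A. Peletier, Spatial segregation limit of a competition-diffusion system, European J. Appl. Math. 10 (1999), 97--115.

\bibitem{DWZ} E. N. Dancer, K. Wang and Z. Zhang, Uniform H\"older estimate for singularly perturbed parabolic systems of Bose--Einstein condensates and competing species, J. Differential Equations 251 (2011), 2737--2769.

\bibitem{Ev} L. C. Evans, A convergence theorem for a chemical diffusion-reaction system, Houston J. Math. 6 (1980), 259--267.

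\bibitem{FR} E. B. Fabes and N. M. Rivi\`ere, Singular integrals with mixed homogeneity, Studia Math. 27 (1966), 19--38.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{KPV} S. Kamin, L. A. Peletier and J. L. V\'azquez, On the Barenblatt equation of elasto-plastic filtration, Indiana Univ. Math. J. 40 (1991), 1333--1362.

\bibitem{KS} D. Kriventsov and M. Soria-Carro, A parabolic free transmission problem: flat free boundaries are smooth, arXiv:2402.16805.

\bibitem{Mo} J. Moser, A Harnack inequality for parabolic differential equations, Comm. Pure Appl. Math. 17 (1964), 101--134.

\bibitem{PS} M. Pierre and D. Schmitt, Blowup in reaction-diffusion systems with dissipation of mass, SIAM J. Math. Anal. 28 (1997), 259--269.

\bibitem{SC} L. Saloff-Coste, Uniformly elliptic operators on Riemannian manifolds, J. Differential Geom. 36 (1992), 417--450.

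\bibitem{SZ} N. Soave and A. Zilio, Uniform bounds for strongly competing systems: the optimal Lipschitz case, Arch. Ration. Mech. Anal. 218 (2015), 647--697.

\bibitem{TT} H. Tavares and S. Terracini, Regularity of the nodal set of segregated critical configurations under a weak reflection law, Calc. Var. Partial Differential Equations 45 (2012), 273--317.

\bibitem{WZ} K. Wang and Z. Zhang, Some new results in competing systems with many species, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 739--761.

\bibitem{Zh} Zexin Zhang, Optimal uniform regularity and asymptotic behavior of solutions to Lotka--Volterra type systems with strong competition and asymmetric coefficients, arXiv:2511.12401.

\end{thebibliography}

\end{document}
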